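# Subquadratic Time Maximum Weight Clique in Unit Disk Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unit disk graph has $n$ points of the plane as its vertices and joins two of them when their distance is at most 1. We find a maximum weight clique in such a graph deterministically in $O(n^{4/3}\log^4 n)$ time. The best previous bound, for unit weights, was $n^{7/3+o(1)}$, and no quadratic algorithm was known even for points in convex position. Our bound extends to translates of any fixed convex body and, with one more logarithmic factor, to finding $k$ points of minimum diameter. We follow the approach of Koo and Moschetti for objects inscribed in a circle: the clique problem becomes a batch of queries on one set of red and blue elements, and one implicit dynamic program answers them all. Our queries concern the sign pattern of a Monge matrix. The main new tool is a sweep of any such pattern by $O(n^{4/3}\log^2 n)$ exchanges of blocks of rows.

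## 1 Introduction

Maximum clique is NP-hard [Kar72], even for intersection graphs of shapes as simple as triangles or ellipses [AW05]. Congruent disks are a well-known exception. The *unit disk graph* of a set $P$ of $n$ points in the plane joins two points when their distance is at most 1. Its cliques are the subsets of $P$ of diameter at most 1, and a largest one can be found in polynomial time [CCJ90].

The input is the point set, so the graph, which may have $\Theta(n^2)$ edges, need not be built. Nevertheless, all exact algorithms found since 1990 take more than quadratic time in the worst case. We give the first subquadratic one.

### 1.1 Related work

**Unit disk graphs.** Clark, Colbourn and Johnson [CCJ90] guess the two farthest points of the clique. The remaining candidates lie in a lens and induce the complement of a bipartite graph, so each guess costs one maximum matching. This takes $O(n^{4.5})$ time. Faster matchings and fewer lenses gave $O(n^{3.5}\log n)$ [AIKS91, Bre96], then $O(n^3\log n)$ [EE94], and then $O(n^{2.5}\log n)$ with only $O(n)$ lenses [EKM23]. Chan observed (see [KeM25]) that one lens can be solved in $n^{4/3+o(1)}$ time, which gives the current bound $n^{7/3+o(1)}$.

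Tkachenko and Wang [TW25] obtained $O(n\log n+n\omega^{4/3+o(1)})$ time, where $\omega$ is the clique number, and a randomized $n^{15/7+o(1)}$ bound for points in convex position. Gao et al. [G+25] raise the question of improving $n^{7/3+o(1)}$. They point out that the lens method would need either $o(n)$ lenses or matchings in $o(n^{4/3})$ time, and they give a near-linear approximation scheme instead.

**Other shapes and objectives.** The problem is also polynomial for translates of a fixed convex set [BGM20], and for disks with a bounded number of radii, by an argument that uses vertical slabs [KeM25]. Finding $k$ points of minimum diameter was studied in [AIKS91, EE94].

**Red and blue points.** Moschetti, Polak and Schmidt [MPS26] reduced maximum clique in circular-arc graphs to a dominance problem on red and blue points. Koo and Moschetti [KM26] extended the reduction to circle trapezoids and inscribed polygons, and handled weights. They store the rows of a large dynamic programming table as persistent trees. Because optimal paths can be uncrossed, a pointwise optimum of two rows is a concatenation, even during lazy propagation. The concatenation idea comes from Korogi [Kor26], and Schmidt [Sch98] used shared trees in a similar way for grid graphs.

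### 1.2 Our contribution

We bring the method of [KM26] to unit disks. All our algorithms are deterministic and run on a real RAM.

**Theorem 1.** *A maximum weight clique of the unit disk graph of $n$ points with real weights can be found in $O(n^{4/3}\log^4 n)$ time.*

Thus the whole problem now has the exponent previously known for a single lens. Two consequences follow by standard arguments.

**Corollary 2.** *If the clique number is $\omega$, a maximum weight clique can be found in $O(n\log n+n\omega^{1/3}\log^4(2\omega))$ time.*

**Corollary 3.** *Given $n$ distinct points in the plane and $2\le k\le n$, a $k$-point subset of minimum diameter can be found in $O(n^{4/3}\log^5 n)$ time.*

The proof uses little about circles.

**Theorem 4.** *Fix a planar convex body $S$, and assume that a line can be intersected with $S-S$ in constant time. A maximum weight clique in the intersection graph of $n$ translates of $S$ can be found in $O(n^{4/3}\log^4 n)$ time.*

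| problem | previous, unit weights | this paper |
|---|---|---|
| unit disks | $n^{7/3+o(1)}$ [EKM23, KeM25] | $O(n^{4/3}\log^4 n)$ |
| centers in convex position | $n^{15/7+o(1)}$ [TW25] | $O(n^{4/3}\log^4 n)$ |
| clique number $\omega$ | $O(n\log n+n\omega^{4/3+o(1)})$ [TW25] | $O(n\log n+n\omega^{1/3}\log^4(2\omega))$ |
| translates of a convex body | polynomial [BGM20] | $O(n^{4/3}\log^4 n)$ |

*Table 1: Exact maximum clique. The new bounds allow real weights.*

Sections 3 and 4 reduce these problems to the following one. A matrix $H$ is *Monge* if, for all rows $b<b'$, the difference $H[b',t]-H[b,t]$ is non-increasing in $t$.

**Problem 5 (Maximum weight compatible set in a Monge matrix, interval queries).** We have constant-time access to a Monge matrix $H$ with at most $n$ rows and $n$ columns. Row $b$ has weight $w_b\ge0$ and column $t$ has weight $c_t\ge0$. They *conflict* if $H[b,t]<0$. A set of rows and columns is *compatible* if it contains no conflict. A query $[i,j]$ asks for the maximum weight of a compatible set whose rows all lie in $[i,j]$.

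Section 5 solves it.

**Theorem 6.** *After $O(n^{4/3}\log^4 n)$ preprocessing time, each query of Problem 5 takes $O(\log n)$ time. An optimal set for one query can be reported within the preprocessing bound.*

### 1.3 Technical overview

**Slabs in place of lenses.** Every clique lies in a convex body $C$ of constant width 1, which spans a vertical slab of width 1. Color red the points of the slab on or below the upper boundary of $C$, and color blue those on or above its lower boundary. Points of $C$ get both colors, and all others get one. No red point is both higher than a blue point and at distance more than 1 from it. As in [MPS26, KM26], maximizing the colored weight under this constraint maximizes the doubly colored weight. This splitting of elements into two copies goes back to Fulkerson [Ful56].

**One matrix for all slabs.** A red point violates the constraint when it lies above the upper unit semicircle around a blue point. These semicircles are translates of a concave function, so their heights form a Monge matrix. Each slab selects an interval of its rows.

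**A short sweep.** Draw row $b$ as the curve $t\mapsto H[b,t]$ and column $t$ as the point $(t,0)$. A compatible set corresponds to a path above its points and below its curves. Sweeping through all crossings of the curves would take quadratic time. We reorder the curves only when a point forces it, and we move whole blocks at once. The resulting orders are those of the positional Burrows–Wheeler transform [Dur14] of the sign pattern of $H$. We bound the number of moves by combining a charging argument of Kempa and Kociumaka [KK20] with the crossing lemma, applied in the manner of Székely [Sze97].

**Exchanging blocks in the table.** Our table has one vector for each gap between consecutive curves, indexed by the start of the path. A block exchange may change almost every entry. We show that the lazy tree of trees from [KM26] can be adapted to perform it in $O(\log^2 n)$ time.

### 1.4 Open problems

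**The exponent.** Take lines as rows, points as columns, and signed vertical distances as entries. With unit weights, a single query then gives the size of a maximum matching between the points and the upper halfplanes, for which [CCCK23] needs $O(n^{4/3+\varepsilon})$ time. With heavy rows, the queries $[b,b]$ solve offline halfplane range counting. A smaller exponent in Theorem 6 would carry over to both problems. We know no such barrier for the clique problem itself.

**Different radii.** Our slab argument needs a common radius. Can it be adapted to speed up the algorithm of [KeM25] for a few radii?

## 2 Preliminaries

**Weights.** Points of negative weight can be deleted, so we assume that weights are non-negative and that $P\neq\emptyset$. We write $w(X)$ and $c(X)$ for total weights. Minima and inequalities of vectors are entrywise, and a scalar added to a vector is added to every entry.

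**Two classical facts.**

**Lemma 7** ([Egg58]; for general norms [Egg65, MS04]). *Let $S_0$ be the unit ball of a norm on the plane. Every set $K$ with $K-K\subseteq S_0$ is contained in a compact convex set $C$ with $C-C=S_0$, that is, in a body of constant width 1.*

**Lemma 8** (crossing lemma [ACNS82]). *A simple graph on $k$ vertices that can be drawn with at most $\chi$ crossings has $O(k+k^{2/3}\chi^{1/3})$ edges.*

**Data structures.** As in [KM26, Section 2], a vector of length $n$ is a persistent segment tree of fixed shape. Each node holds an additive offset and the last entry of its range. The following operations take $O(\log n)$ time and leave their arguments intact:

- creating a constant vector (by sharing subtrees), reading an entry, or adding a scalar to a range;
- concatenating a prefix of one vector with the complementary suffix of another;
- finding where a monotone predicate switches, if it is computable in constant time from an index and the entries of $O(1)$ vectors at that index.

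Lists are stored in the leaves of AVL trees. Splitting or joining such trees takes $O(\log n)$ primitive operations, each of which takes a root apart into its two subtrees or creates a root over two trees [BFS16].

## 3 The reduction for unit disk graphs

Write $p=(x_p,y_p)$, and translate so that all $y_p$ lie in $[0,h]$. Let $g(z)=\sqrt{1-z^2}$ on $[-1,1]$, and let $P_a=\{p\in P: a\le x_p\le a+1\}$. Two distinct points $p,q\in P_a$ are adjacent exactly when the inequality
$$y_p-y_q\le g(x_p-x_q)\tag{1}$$
holds both for $(p,q)$ and for $(q,p)$.

A pair of subsets $R,B\subseteq P_a$, the red and the blue points, is *compatible* if (1) holds for all $p\in R$ and $q\in B$. The two sets may overlap. Let $\operatorname{mwcs}(a)$ be the maximum of $w(R)+w(B)$ over compatible pairs.

**Lemma 9.** *If $(R,B)$ is compatible in $P_a$, then $R\cap B$ is a clique of weight at least $w(R)+w(B)-w(P_a)$. For every clique $K$ there is an $a$ with $K\subseteq P_a$ and $\operatorname{mwcs}(a)\ge w(P_a)+w(K)$.*

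*Proof.* Two points of $R\cap B$ satisfy (1) in both orders, and $w(R\cap B)=w(R)+w(B)-w(R\cup B)$. This proves the first claim.

For the second, take $C\supseteq K$ from Lemma 7. Its projection on the $x$-axis is an interval $[a,a+1]$. Put $p\in P_a$ in $R$ if the closed upward ray from $p$ meets $C$, and in $B$ if the closed downward ray does. Every vertical line in the slab meets $C$, so $R\cup B=P_a$. Also $K\subseteq R\cap B$. Hence $w(R)+w(B)\ge w(P_a)+w(K)$.

For $p\in R$ and $q\in B$, let $p',q'\in C$ lie on the respective rays. Since $p'-q'$ lies in the unit ball,
$$y_p-y_q\le y_{p'}-y_{q'}\le g(x_p-x_q).$$
So the pair is compatible. ∎

Let $\mathcal A$ consist of the values $x_p$ and $x_p-1$ for $p\in P$, together with the midpoints between consecutive such values. Then $|\mathcal A|\le4n$, and every non-empty set $P_a$ occurs for some $a\in\mathcal A$.

**One matrix for all slabs.** A query of Problem 5 restricts only the rows, so we add rows that restrict the columns. For each $a\in\mathcal A$, create two *guards* at $(a,h)$ and $(a+1,h)$, each of weight $\Gamma=w(P)+1$. The rows are the points of $P$ and the guards, by decreasing $x$-coordinate. The columns are the points of $P$, by increasing $x$-coordinate. Ties are broken arbitrarily.

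Choose $\delta\in(0,1]$ so that no column $p$ and row $q$ satisfy $0<\bigl||x_p-x_q|-1\bigr|<\delta$. Binary searches for the values $x_p\pm1$ find such a $\delta$ in $O(n\log n)$ time. Define a continuous function $\hat g:\mathbb R\to\mathbb R$ as follows:

- it equals $g$ on $[-1+\delta,1-\delta]$ and at $\pm1$;
- it is linear on $[-1,-1+\delta]$ and on $[1-\delta,1]$;
- outside $[-1,1]$ it decreases with $|z|$ at rate $(h+2)/\delta$.

Since $g$ is concave with values in $[0,1]$, the two chords have slopes of absolute value at most $1/\delta$, and $\hat g$ is concave. Set
$$H[q,p]=y_q+\hat g(x_p-x_q)-y_p .$$
For $d\ge0$, the function $\hat g(z+d)-\hat g(z)$ is non-increasing in $z$, so $H$ is Monge.

If $|x_p-x_q|\le1$, then $\hat g(x_p-x_q)=g(x_p-x_q)$, so $q$ and $p$ conflict exactly when (1) fails. If $|x_p-x_q|>1$, then $\hat g(x_p-x_q)\le-h-1$, so they always conflict. Our algorithm only compares entries of $H$ with each other and with 0, so the square roots can be removed by squaring.

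**Lemma 10.** *Let $a\in\mathcal A$. Query the interval of rows with $x$-coordinate in $[a,a+1]$, and suppose it contains $\nu_a$ guards. The answer is $\nu_a\Gamma+\operatorname{mwcs}(a)$, and every optimal set consists of these guards and an optimal compatible pair in $P_a$.*

*Proof.* An optimal set contains all $\nu_a$ guards, since otherwise adding a guard and dropping all columns would increase its weight. Every column outside the slab conflicts with the guard at $(a,h)$ or the one at $(a+1,h)$. No column inside the slab conflicts with a guard inside it, because $y_p\le h$ and $g\ge0$. What remains to be chosen is exactly a compatible pair in $P_a$. ∎

**Theorem 11.** *A maximum weight clique of a unit disk graph can be found with $O(n\log n)$ additional time from one instance of Problem 5 of size at most $9n$, using at most $4n$ queries and one reported set.*

*Proof.* Lemma 10 gives $\operatorname{mwcs}(a)$ for all $a\in\mathcal A$. Sorting and prefix sums give the row intervals, $\nu_a$ and $w(P_a)$. Choose $a$ maximizing $\operatorname{mwcs}(a)-w(P_a)$, and report an optimal pair $(R,B)$ for it. By Lemma 9, $R\cap B$ is a clique at least as heavy as any other. ∎

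## 4 The reduction for translates of a convex body

The translates $p+S$ and $q+S$ intersect exactly when $p-q$ lies in $S_0=S-S$, which is the unit ball of a norm. Apply a vertical shear and scale both axes so that $(1,0)$ is a rightmost point of $S_0$ and the largest $y$-coordinate in $S_0$ is 1. Then
$$S_0=\{(x,y): |x|\le1,\ -g(-x)\le y\le g(x)\}$$
for a concave function $g:[-1,1]\to[0,1]$, which we can evaluate in constant time.

**Theorem 12.** *Theorem 11 also holds for the intersection graph of $n$ translates of $S$.*

*Proof.* Use this $g$ in Section 3. By the displayed formula, adjacency in $P_a$ is again (1) in both orders. The body $C$ of Lemma 7 satisfies $C-C=S_0$, so its projection on the $x$-axis has length 1, and Lemma 9 follows as before. The construction of $H$ and Lemma 10 used only that $g$ is concave with values in $[0,1]$. ∎

## 5 The data structure for Problem 5

We now prove Theorem 6. Repeating the last row or column with weight 0, we assume that $H$ is $n\times n$ with $n\ge2$. Let $L_t$ be the set of rows that conflict with column $t$. Put $\sigma_b(t)=0$ if $b\in L_t$, and $\sigma_b(t)=1$ otherwise.

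### The schedule

We maintain a list of the rows, initially $\pi_0=(1,\dots,n)$. A *block* is a contiguous part of the list, and a *swap* exchanges two adjacent blocks. We identify blocks and prefixes with their sets of rows.

In *round* $t=1,\dots,n$, we obtain $\pi_t$ from $\pi_{t-1}$ by moving $L_t$ to the front, keeping the order within $L_t$ and within its complement. To do so, we take the maximal blocks of $L_t$ from front to back, and swap each with the block of all preceding rows outside $L_t$, if there are any. The round ends with a *toll step* for column $t$, which leaves the list unchanged. At that step $L_t$ is a prefix.

After round $n$, for $b=n,\dots,1$, we swap row $b$ with the block of all smaller rows preceding it, if there are any. The list ends as $(n,\dots,1)$. We call this sequence of swaps and toll steps the *schedule*.

**Lemma 13.** *Let $b<b'$. If $b'$ precedes $b$ at some moment of round $t$, then $H[b',t']<H[b,t']$ for all $t'\ge t$. Any two rows change their relative order exactly once in the schedule.*

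*Proof.* Row $b'$ overtook $b$ in some round $s\le t$, so $H[b',s]<0\le H[b,s]$. By the Monge property, $H[b',t']<H[b,t']$ for all $t'\ge s$. Hence $b$ cannot overtake $b'$ in any later round. In the final swaps, rows overtake only smaller rows, and at the end every pair is reversed. ∎

### The length of the schedule

A *break* in round $t$ is a pair of neighbors in $\pi_{t-1}$ of which exactly one is in $L_t$. A round has at most as many swaps as breaks.

For an interval $I$ of columns, the *patterns* on $I$ are the distinct restrictions $\sigma_b|_I$. Two rows *cross in $I$* if each has a 0 at some column of $I$ where the other has a 1. Let $\chi(I)$ be the number of pairs of rows that cross in $I$.

**Lemma 14.** *An interval $I$ of $k$ columns has $O(k+k^{2/3}\chi(I)^{1/3})$ patterns.*

*Proof.* We draw a graph on $I$ whose edges are patterns. For $t\in I$, define a continuous function $f_t:\mathbb R\to\mathbb R$ by
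$$f_t(b)=H[b,t]+\eta_t-\varepsilon bt\qquad(b=1,\dots,n),$$
interpolating linearly and continuing with slope $-t$ outside $[1,n]$. Here $\eta_t\in(\varepsilon n^2,2\varepsilon n^2)$. For small $\varepsilon>0$, the value $f_t(b)$ is positive if $\sigma_b(t)=1$ and negative otherwise.

For $t<t'$, the Monge property makes $f_{t'}-f_t$ a strictly decreasing bijection of $\mathbb R$. So the graphs of any two of the functions meet exactly once. We choose the $\eta_t$ generically, so that no three share a point.

*Edges.* At most $k+1$ patterns have no 0 before a 1. Let $\tau=\sigma_b|_I$ be any other pattern. The continuous function
$$\min_{\tau(t)=1}f_t-\max_{\tau(t)=0}f_t$$
is positive at $b$ and tends to $-\infty$ at $+\infty$, so it vanishes at some $\alpha>b$. Thus there are columns $\ell,r$ with $\tau(\ell)=0$, $\tau(r)=1$ and $f_\ell(\alpha)=f_r(\alpha)=\beta$, where $\beta$ is the common value of the minimum and the maximum. Since $f_r-f_\ell$ is positive at $b$ and zero at $\alpha>b$, we have $\ell<r$.

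Put $e_\tau(t)=f_t(\alpha)-\beta$. This vanishes only at $\ell$ and $r$. At every other column it is positive if $\tau(t)=1$ and negative if $\tau(t)=0$. The pair $(\ell,r)$ determines $(\alpha,\beta)$, and therefore $\tau$. So assigning the edge $\ell r$ to $\tau$ gives a simple graph on $I$.

*Crossings.* Place vertex $t$ at $(t,0)$. Draw the edge of $\tau$ as the polygonal line through the points $(t,e_\tau(t))$ for $\ell\le t\le r$. It avoids all other vertices.

Let $\tau'$ be a second pattern, with parameter $\alpha'\ge\alpha$. If $\alpha'=\alpha$, then $e_{\tau'}-e_\tau$ is a nonzero constant, and the two edges are disjoint. Otherwise $e_{\tau'}-e_\tau$ is strictly decreasing on $I$, so the edges meet at most once. If they meet at an interior point, then $e_{\tau'}(\ell)>0>e_{\tau'}(r)$. This gives $\tau'(\ell)=1$ and $\tau'(r)=0$, so any two rows with patterns $\tau$ and $\tau'$ cross in $I$.

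The drawing therefore has at most $\chi(I)$ crossings, and Lemma 8 applies. ∎

**Lemma 15.** *There are $O(n^{4/3}\log^2 n)$ breaks in total.*

*Proof.* Consider a break between rows $b$ and $b'$ in round $t$.

Suppose first that $\sigma_b$ and $\sigma_{b'}$ agree on $[1,t-1]$. Column $t$ splits the rows that agree with them on $[1,t-1]$ into two classes. Charge the break to one of $b,b'$ whose class is at most half of the whole. A row's class can halve at most $\log_2 n$ times, and a row has at most two neighbors in each round. So there are at most $2n\log_2 n$ such breaks.

Otherwise, let $s$ be the last column before $t$ at which the two rows differ. Let $k$ be the power of two with $k\le t-s<2k$, and let $j$ be a multiple of $k$ in $(s,t]$. Assign the break to $(k,j)$. The window
$$I=I_{k,j}=(j-2k,\,j+2k)\cap[1,n]$$
contains both $s$ and $t$.

Fix $(k,j)$. For a pattern $\tau$ on $I$, let $N_u(\tau)$ be the number of patterns on $I$ that agree with $\tau$ on $[j,u]$. The patterns of $b$ and $b'$ agree on $[j,t-1]$ and differ at $t$. So one of them, $\tau$, satisfies $N_t(\tau)\le N_{t-1}(\tau)/2$. Charge the break to $(\tau,t)$. For each $\tau$, at most $\log_2 n$ values of $t$ are possible.

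The list $\pi_{t-1}$ is sorted lexicographically by $(\sigma_b(t-1),\dots,\sigma_b(1),b)$. Hence the rows that agree with $\tau$ on $I\cap[1,t-1]$ form a block. A break charged to $(\tau,t)$ has one row in this block and the other outside it, since they differ at $s$. So $(\tau,t)$ is charged at most twice. By Lemma 14, the number of breaks assigned to $(k,j)$ is
$$O\bigl((k+k^{2/3}\chi(I_{k,j})^{1/3})\log n\bigr).$$

If rows $b<b'$ cross in a window, then the non-increasing function $H[b',\cdot]-H[b,\cdot]$ takes both signs there. The window thus contains the last column at which this function is positive. For fixed $k$, a column lies in at most four windows, so $\sum_j\chi(I_{k,j})\le2n^2$. There are at most $n/k$ values of $j$, and Hölder's inequality gives
$$\sum_j\bigl(k+k^{2/3}\chi(I_{k,j})^{1/3}\bigr)\le n+k^{2/3}(n/k)^{2/3}(2n^2)^{1/3}=O(n^{4/3}).$$
Summing over the $O(\log n)$ values of $k$ proves the lemma. ∎

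**Lemma 16.** *The schedule has $M=O(n^{4/3}\log^2 n)$ steps. It can be computed in $O(n^{4/3}\log^4 n)$ time, with each step given by positions in the list.*

*Proof.* The bound on $M$ follows from Lemma 15. Keep the list in an AVL tree with subtree sizes. In the style of [OvL81], each node also stores the lower and upper envelopes of its block. These are two vectors indexed by columns. For every $t'$ from the current round $t$ on, they name a row of the block that minimizes, respectively maximizes, $H[\cdot,t']$. At a leaf they are constant.

Suppose that a node is created over blocks $Z_1,Z_2$, which appear in this order just before or just after the current swap. For $b\in Z_1$ and $b'\in Z_2$, consider the predicate $H[b',t']<H[b,t']$ on $t'\ge t$. If $b<b'$, it can only switch from false to true, by the Monge property. If $b>b'$, it is always false, by Lemma 13. The predicates
$$\min_{Z_2}H[\cdot,t']<\min_{Z_1}H[\cdot,t']\qquad\text{and}\qquad\max_{Z_2}H[\cdot,t']<\max_{Z_1}H[\cdot,t']$$
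are built from these by "and" and "or", so they are monotone too. Each new envelope is therefore obtained by one binary search and one concatenation. So the initial tree takes $O(n\log n)$ time, and a swap, which is $O(1)$ splits and joins, takes $O(\log^2 n)$ time.

To find the maximal blocks of $L_t$, explore the tree from the root. Expand a node only if its envelopes show rows both inside and outside $L_t$. Every expanded node contains a break. With $\rho$ breaks in the round, we visit $O(1+\rho\log n)$ nodes, at $O(\log n)$ time each.

The final swaps are determined by the rank in $\pi_n$ of each row $b$ among the rows $1,\dots,b$. These ranks take $O(n\log n)$ time. ∎

### The dynamic program

Let $\lambda_u$ be the list after $u$ steps. A *path from $i$* is a sequence $X_0,\dots,X_u$, where $X_v$ is a possibly empty prefix of $\lambda_v$. We set $X_{-1}=[1,i-1]$. Informally, $X_v$ is the set of curves below the path. The path pays

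- $w_b$ each time row $b$ *enters*, that is, for each $v\ge0$ with $b\in X_v\setminus X_{v-1}$;
- $c_t$ if some step $v\le u$ is the toll step of column $t$ and $L_t\not\subseteq X_{v-1}$.

Let $D_u(X)[i]$ be the minimum cost of a path from $i$ with $X_u=X$. We regard $D_u(X)$ as a vector indexed by $i\in[1,n]$. Replacing the last set of a path shows that, for any two prefixes $X,X'$ of $\lambda_u$,
$$D_u(X)\le D_u(X')+w(X\setminus X').\tag{2}$$
In particular, $D_u(X)\le D_u(X')$ when $X\subseteq X'$.

**Lemma 17.** *The answer to the query $[i,j]$ is $w([i,n])+c([1,n])-D_M([j+1,n])[i]$. The columns left unpaid by an optimal path are the columns of an optimal compatible set.*

*Proof.* Write $\Sigma=w([i,n])+c([1,n])$. Take a path from $i$ with $X_M=[j+1,n]$. Let $B$ be the set of rows in none of $X_{-1},\dots,X_M$, so $B\subseteq[i,j]$. Let $R$ be the set of unpaid columns. For $t\in R$, the set $L_t$ lies in some $X_v$ and so avoids $B$. Hence $B$ and $R$ are compatible. Every row of $[i,n]\setminus B$ enters at least once, so the path costs at least $\Sigma-w(B)-c(R)$.

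Conversely, let rows $B\subseteq[i,j]$ and columns $R$ be compatible. Let $X_v$ be the longest prefix of $\lambda_v$ that avoids $B$. For $t\in R$, at its toll step $L_t$ is a prefix avoiding $B$, so $t$ is unpaid.

A row $b\notin B$ lies in $X_v$ exactly when it precedes every row of $B$. By Lemma 13, the set of such $v$ is an intersection of intervals, and hence an interval. So $b$ enters at most once. If $b<i$, it lies in both $X_{-1}$ and $X_0$, so it never enters. The path thus costs at most $\Sigma-w(B)-c(R)$. Finally $X_M\supseteq[j+1,n]$, so by (2) the same bound holds for $D_M([j+1,n])[i]$. ∎

Below, $D$ and $D'$ denote the tables before and after one step. Juxtaposition of blocks denotes their union.

**Lemma 18.** *At the toll step of column $t$, every prefix $X\subseteq L_t$ satisfies*
$$D'(X)=\min\bigl(D(X)+c_t,\ D(L_t)\bigr).\tag{3}$$
*At a swap that turns the list $A,Y,Z,\dots$ into $A,Z,Y,\dots$, all prefixes $Z'$ of $Z$ and $Y'$ of $Y$ satisfy*
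$$D'(AZ')=\min\bigl(D(A)+w(Z'),\ D(AYZ')\bigr),\tag{4}$$
$$D'(AZY')=\min\bigl(D(AY')+w(Z),\ D(AYZ)\bigr).\tag{5}$$
*All other prefixes keep their vectors, as do $L_t$ in the first case and $A$ and $AYZ$ in the second.*

*Proof.* The vector $D'(X)$ is the minimum, over prefixes $X'$ of the old list, of $D(X')+w(X\setminus X')$ plus any toll due at $X'$. If $X$ is an old prefix at which no toll is due, then (2) gives $D'(X)=D(X)$. This covers the last sentence, and (3) for $X=L_t$.

At a toll step with $X\subsetneq L_t$, inequality (2) shows that the best paying choice is $X'=X$ and the best other choice is $X'=L_t$. This is (3).

At a swap, let $A\subseteq X\subseteq AYZ$. If $X'\subseteq AY$, then $w(X\setminus X')=w((X\setminus Z)\setminus X')+w(X\cap Z)$. By (2), the best such choice is $X'=X\setminus Z$. If $X'\supseteq AY$, then $w(X\setminus X')=w((X\cup Y)\setminus X')$, and the best choice is $X'=X\cup Y$. Taking $X=AZ'$ and $X=AZY'$ gives (4) and (5). ∎

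### Evaluating the table implicitly

The next two lemmas adapt the uncrossing and concatenation arguments of [KM26].

**Lemma 19.** *If $X\subseteq X'$ are prefixes of $\lambda_u$, then $D_u(X')[i]-D_u(X)[i]$ is non-increasing in $i$.*

*Proof.* Let $i<i'$. Take optimal paths from $i$ to $X'$ and from $i'$ to $X$. At each step their two sets are nested. So the stepwise intersections form a path from $i$ to $X$, and the stepwise unions form a path from $i'$ to $X'$. The new pair pays the same total toll as the old pair.

A row that enters one of the new paths at some step enters one of the old paths at that step. A row that enters both new paths at some step enters both old ones. Hence
$$D_u(X)[i]+D_u(X')[i']\le D_u(X')[i]+D_u(X)[i'].\qquad∎$$

**Lemma 20.** *Let $X\subseteq X'\subseteq X''$ be prefixes of $\lambda_u$, with vectors $U,W,V$ in $D_u$.*

*(a) For any scalar $\kappa$, the vector $\min(U+\kappa,V)$ can be built from $U$ and $V$ in $O(\log n)$ time.*

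*(b) If $E$ is any vector with $W=\min(E,\ U+w(X'\setminus X),\ V)$, then $W$ can be built from $E$, $U$ and $V$ in $O(\log n)$ time.*

*Proof.* By Lemma 19, $V-U$ is non-increasing, so (a) takes one binary search and one concatenation.

For (b), the vector $W-U$ is non-increasing and at most $w(X'\setminus X)$. So $W=U+w(X'\setminus X)$ holds on an initial interval of indices. Similarly, $V-W$ is non-increasing and non-negative, so $W=V$ holds on a final interval. At all remaining indices, $W=E$. Each entry of $W$ is computable from the entries of $E,U,V$ at the same index. Two binary searches therefore find the intervals, and two concatenations build $W$. ∎

A *piece* for a non-empty block $Z$ is a triple $(U,T,V)$, where $U$ and $V$ are vectors and $T$ is an AVL tree whose leaves are the rows of $Z$. Every node stores the size and weight of its block. Every internal node also stores a vector $E$ and a scalar tag $\gamma$. We write $T+\kappa$ for the tree obtained by copying the root and adding $\kappa$ to its tag. A leaf is left unchanged.

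A piece *defines* a vector $F(Z')$ for each prefix $Z'$ of $Z$. First, $F(\emptyset)=U$ and $F(Z)=V$. If the root has subtrees $T_1,T_2$ with blocks $Z_1,Z_2$, let
$$W=\min\bigl(E+\gamma,\ U+w(Z_1),\ V\bigr).$$
The other vectors are those defined by $(U,T_1+\gamma,W)$ for $Z_1$ and by $(W,T_2+\gamma,V)$ for $Z_2$. Passing to these two pieces is called *opening*.

If $A$ is the prefix preceding $Z$, the piece is *correct* for $D$ when $F(Z')=D(AZ')$ for all $Z'$. Opening a correct piece gives two correct pieces, and takes $O(\log n)$ time by Lemma 20(b). Conversely, correct pieces $(U,T_1,W)$ and $(W,T_2,V)$ for adjacent blocks can be put under a new root with $E=W$ and $\gamma=0$. The result is correct by (2). These are the two primitives needed for AVL trees, so correct pieces can be split and joined in $O(\log^2 n)$ time.

A whole block can be updated by changing just one tag and the two outer vectors.

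**Lemma 21.** *Let $(U,T,V)$ be a correct piece for $Z$ that defines $F$. Suppose that*
$$U'\le U+\kappa,\qquad V'\le V+\kappa,\qquad U'\le V'\le U'+w(Z).$$
*Then $(U',T+\kappa,V')$ defines the vectors $\min\bigl(F(Z')+\kappa,\ U'+w(Z'),\ V'\bigr)$.*

*Proof.* We use induction on $T$. For $Z'=\emptyset$ and $Z'=Z$, the hypotheses show that the formula gives $U'$ and $V'$. This settles leaves.

Otherwise, let $W$ and $W'$ be the middle vectors obtained by opening the old and the new piece. The first two hypotheses give
$$W'=\min\bigl(W+\kappa,\ U'+w(Z_1),\ V'\bigr).\tag{6}$$
By (2), $W\ge U$ and $W\ge V-w(Z_2)$. So each term of (6) is at least $U'$ and at least $V'-w(Z_2)$. Together with the upper bounds in (6), this verifies the hypotheses for both halves.

For a prefix $Z'$ of $Z_1$, induction gives the vector $\min(F(Z')+\kappa,\ U'+w(Z'),\ W')$. Substitute (6). The terms $W+\kappa$ and $U'+w(Z_1)$ are redundant, since $F(Z')\le W$ and $w(Z')\le w(Z_1)$.

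For $Z'=Z_1Z''$, induction gives $\min(F(Z')+\kappa,\ W'+w(Z''),\ V')$. Substitute (6) again. The terms $W+\kappa+w(Z'')$ and $V'+w(Z'')$ are redundant, since $F(Z')\le W+w(Z'')$ and $w(Z'')\ge0$.

In both cases the claimed formula remains. ∎

**Proof of Theorem 6.** Compute the schedule by Lemma 16. We maintain a correct piece for the whole list.

*Initialization.* We have $D_0([1,b])[i]=w([i,b])$, which is 0 for $i>b$. Each of these vectors is obtained from the previous one by a range addition. So the first piece takes $O(n\log n)$ time.

*Toll steps.* If $L_t$ is empty, nothing changes. Otherwise split off the piece $(U,T,V)$ for $L_t$. Build $U'=D'(\emptyset)=\min(U+c_t,V)$ by Lemma 20(a), and replace the piece by $(U',T+c_t,V)$. The first two hypotheses of Lemma 21 are clear, and the third is (2) for $D'$. By (3), the new piece defines $\min(D'(X),\ D'(\emptyset)+w(X))$, which equals $D'(X)$ by (2).

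*Swaps.* Split off the pieces $(U,T_Y,W)$ for $Y$ and $(W,T_Z,V)$ for $Z$. Build $W'=D'(AZ)=\min(U+w(Z),V)$ by Lemma 20(a). Replace the two pieces by
$$(U,\ T_Z,\ W')\qquad\text{and}\qquad(W',\ T_Y+w(Z),\ V).$$
For the first, Lemma 21 with $\kappa=0$ requires $U\le W$ and $W'\le V$. For the second, with $\kappa=w(Z)$, it requires $W'\le U+w(Z)$ and $V\le W+w(Z)$. These follow from (2) and the definition of $W'$. In both cases the third hypothesis is (2) for $D'$.

By (4) and (5), the new pieces define
$$\min\bigl(D'(AZ'),\ D'(AZ)\bigr)\qquad\text{and}\qquad\min\bigl(D'(AZY'),\ D'(AZ)+w(Y')\bigr).$$
By (2), these equal $D'(AZ')$ and $D'(AZY')$.

In either kind of step, the other pieces remain correct by Lemma 18, and we join all pieces in their new order. A step takes $O(\log^2 n)$ time, so the $M$ steps take $O(n^{4/3}\log^4 n)$ time.

*Queries.* Open the final piece completely, in $O(n\log n)$ time, and store its $n+1$ vectors. By Lemma 17, a query needs one entry and precomputed sums of weights.

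*Reporting.* No node is ever modified, so we can retain the piece of every step. Any entry $D_u(X)[i]$, with $X$ given by its length, is then available in $O(\log^2 n)$ time by opening along one branch. Lemma 18 leaves at most two candidate predecessors at each step. So we can trace an optimal path backwards in $O(M\log^2 n)$ time.

By Lemma 17, the unpaid columns $R$ of this path are those of an optimal set. We complete $R$ with all rows of $[i,j]$ whose minimum over $R$ is non-negative, or with all of $[i,j]$ if $R$ is empty. The row minima of this Monge submatrix take $O(n)$ time [A+87]. ∎

## 6 Assembling the results

**Proof of Theorem 1.** Apply Theorem 6 to the instance of Theorem 11. Preprocessing and reporting take $O(n^{4/3}\log^4 n)$ time, and the queries take $O(n\log n)$ time. ∎

**Proof of Corollary 2.** We localize with a grid, as in [TW25]. Repeatedly take the smallest remaining $x$-coordinate $x_0$, and make a strip of the remaining points with $x\le x_0+1$. Points whose strip numbers differ by at least 2 are more than 1 apart. Do the same for $y$.

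Each resulting cell fits in a unit square, whose four quarters are cliques, so it holds at most $4\omega$ points. Every clique lies in a $2\times2$ group of cells. The non-empty groups are formed by sorting in $O(n\log n)$ time. Each has at most $16\omega$ points, and their sizes sum to at most $4n$. Running Theorem 1 on every group gives the bound. ∎

**Proof of Corollary 3.** The optimum is one of the $\binom n2$ pairwise distances. We binary search on its rank, selecting the distance $d$ of a given rank in $O(n^{4/3}\log n)$ time [WZ23]. After scaling by $1/d$, Theorem 1 with unit weights finds $k$ points of diameter at most $d$ if they exist. There are $O(\log n)$ iterations. ∎

**Proof of Theorem 4.** Apply Theorem 6 to the instance of Theorem 12. ∎

## References

- [A+87] A. Aggarwal, M. Klawe, S. Moran, P. Shor, R. Wilber. Geometric applications of a matrix-searching algorithm. *Algorithmica*, 1987.
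- [ACNS82] M. Ajtai, V. Chvátal, M. Newborn, E. Szemerédi. Crossing-free subgraphs. *Ann. Discrete Math.*, 1982.
- [AIKS91] A. Aggarwal, H. Imai, N. Katoh, S. Suri. Finding $k$ points with minimum diameter and related problems. *J. Algorithms*, 1991.
- [AW05] C. Ambühl, U. Wagner. The clique problem in intersection graphs of ellipses and triangles. *Theory Comput. Syst.*, 2005.
- [BFS16] G. Blelloch, D. Ferizovic, Y. Sun. Just join for parallel ordered sets. SPAA 2016.
- [BGM20] É. Bonnet, N. Grelier, T. Miltzow. Maximum clique in disk-like intersection graphs. FSTTCS 2020.
- [Bre96] H. Breu. *Algorithmic aspects of constrained unit disk graphs*. PhD thesis, UBC, 1996.
- [CCCK23] S. Cabello, S.-W. Cheng, O. Cheong, C. Knauer. Geometric matching and bottleneck problems. arXiv:2310.02637.
- [CCJ90] B. Clark, C. Colbourn, D. Johnson. Unit disk graphs. *Discrete Math.*, 1990.
- [Dur14] R. Durbin. Efficient haplotype matching and storage using the positional Burrows–Wheeler transform (PBWT). *Bioinformatics*, 2014.
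- [EE94] D. Eppstein, J. Erickson. Iterated nearest neighbors and finding minimal polytopes. *Discrete Comput. Geom.*, 1994.
- [Egg58] H. G. Eggleston. *Convexity*. Cambridge University Press, 1958.
- [Egg65] H. G. Eggleston. Sets of constant width in finite dimensional Banach spaces. *Israel J. Math.*, 1965.
- [EKM23] J. Espenant, J. M. Keil, D. Mondal. Finding a maximum clique in a disk graph. SoCG 2023.
- [Ful56] D. R. Fulkerson. Note on Dilworth's decomposition theorem for partially ordered sets. *Proc. AMS*, 1956.
- [G+25] J. Gao, P. Gawrychowski, P. Giannopoulos, W. Mulzer, S. Singh, F. Staals, M. Zehavi. Near-linear and parameterized approximations for maximum cliques in disk graphs. arXiv:2512.09899.
- [Kar72] R. Karp. Reducibility among combinatorial problems. In *Complexity of Computer Computations*, 1972.
- [KeM25] J. M. Keil, D. Mondal. The maximum clique problem in a disk graph made easy. SoCG 2025.
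- [KK20] D. Kempa, T. Kociumaka. Resolution of the Burrows–Wheeler transform conjecture. FOCS 2020.
- [KM26] J. Koo, D. Moschetti. Near-linear time maximum weight clique for objects inscribed in a circle. arXiv:2611.37563.
- [Kor26] K. Korogi. Near-linear preprocessing for range weighted longest increasing subsequence queries. arXiv:2610.20983.
- [MPS26] D. Moschetti, A. Polak, J. Schmidt. Near-linear time maximum clique in circular arc graphs. arXiv:2610.24339.
- [MS04] H. Martini, K. Swanepoel. The geometry of Minkowski spaces: a survey. Part II. *Expo. Math.*, 2004.
- [OvL81] M. Overmars, J. van Leeuwen. Maintenance of configurations in the plane. *J. Comput. Syst. Sci.*, 1981.
- [Sch98] J. P. Schmidt. All highest scoring paths in weighted grid graphs and their application to finding all approximate repeats in strings. *SIAM J. Comput.*, 1998.
- [Sze97] L. Székely. Crossing numbers and hard Erdős problems in discrete geometry. *Combin. Probab. Comput.*, 1997.
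- [TW25] A. Tkachenko, H. Wang. Computing maximum cliques in unit disk graphs. arXiv:2506.21926.
- [WZ23] H. Wang, Y. Zhao. Improved algorithms for distance selection and related problems. ESA 2023.

**AI disclosure.** This paper was written by an AI system. The proofs have not been machine-checked, and the algorithm has not been implemented.
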